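\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\newtheorem*{rem}{Remark}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathrm E}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\bo}{\hat 0}
\newcommand{\tp}{\hat 1}

\begin{document}

\title[Harnack inequalities and matching bounds]{Harnack inequalities and matching convergence bounds for monotone Markov chains on lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Harnack inequality for two monotone Markov chains on lozenge tilings, the Luby--Randall--Sinclair chain and the two-component Gibbs sampler. It holds in every simply connected region and from every starting point. It implies hypercontractivity and, for the first chain, a logarithmic Sobolev inequality whose constant is at most of the order of the squared diameter. For Gelfand--Tsetlin patterns with arbitrary boundary rows and bounded aspect ratio, it yields upper and lower bounds on the total variation distance that agree, at all times, up to a constant factor. These chains therefore have a cutoff if and only if an explicit parameter of the shape tends to infinity, and we find its location and window. For this family, the results supply the matching bounds sought in [Khare and Mukherjee, \emph{Ann. Appl. Probab.} \textbf{23} (2013) 811--833] and [Wilson, \emph{Ann. Appl. Probab.} \textbf{14} (2004) 274--325].
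\end{abstract}

\subjclass[2020]{Primary 60J10; secondary 60J27, 60K35, 82B20}
\keywords{Stochastic monotonicity, cutoff, Harnack inequality, logarithmic Sobolev inequality, lozenge tilings, Gelfand--Tsetlin patterns}
\maketitle

\section{Introduction}\label{s1}

Markov chains are the usual means of sampling from large combinatorial sets, and the first question about such a chain is how long it must be run. When the state space is partially ordered and the chain respects the order, one monotone eigenfunction gives both an upper and a lower bound on the answer. This method is due to Wilson \cite{W} and to Diaconis, Khare and Saloff-Coste \cite{DKS}. Khare and Mukherjee \cite{KM} gave it a general form for multivariate chains and arbitrary starting points. Its weakness is that the two bounds do not match. The upper bound waits until the expected gap between two copies of the chain is less than one unit, whereas the chain should be mixed once that gap is smaller than the equilibrium fluctuations. Closing the difference is the first problem raised at the end of \cite{KM}.

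In this paper we close it for a large family of the chains for which Wilson devised the method, those on lozenge tilings. The usual argument shows that the Lipschitz constant of $P_tf$ decays exponentially. We show that the Lipschitz constant of $\log P_tf$ decays at the same rate, and that after a diffusive time it has a bound independent of $f$; see Theorems \ref{harnack} and \ref{gibbs}. \emph{This Harnack inequality holds in every simply connected region, and its proof needs no information about the limit shape or the frozen regions.} By a general result, Theorem \ref{upper}, it gives bounds from an arbitrary starting point, hypercontractivity and a logarithmic Sobolev inequality. When the region is that of a Gelfand--Tsetlin pattern, we prove lower bounds that match up to a constant factor; see Theorems \ref{match} and \ref{gibbsmatch}.

Earlier sharp results concern one-dimensional interfaces, particle systems or Gaussian fields. Lacoin \cite{L} proved cutoff for a single lattice path, that is, for exclusion on a segment. Caputo, Labb\'e and Lacoin \cite{CLL1,CLL2} treated one-dimensional interfaces with continuous heights, and Ganguly and Gheissari \cite{GG} the two-dimensional lattice free field. Recent general results are those of Hermon, Kozma and Salez \cite{HKS} on exclusion, and of Pedrotti and Salez \cite{PS}, who bound the mixing window in terms of a local Poincar\'e constant. For exclusion, the diffusive logarithmic Sobolev inequality is classical \cite{LY}. For the chain of Luby, Randall and Sinclair \cite{LRS}, the best published bounds known to us are Wilson's. They differ by a factor of six on the regular hexagon. The single-flip dynamics on tilings is a different chain, for which the exponent of the mixing time is known in several classes of regions \cite{CMT,LT,AT}.

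An example shows the form of the results. Fix integers $\lambda_1\ge\dots\ge\lambda_T\ge0$, not all equal, with $\lambda_1\le T$. A Gelfand--Tsetlin pattern with top row $\lambda$ is an integer array $(\lambda^s_i)_{1\le i\le s\le T}$ with $\lambda^T=\lambda$ and $\lambda^{s+1}_i\ge\lambda^s_i\ge\lambda^{s+1}_{i+1}$. These arrays encode the semistandard Young tableaux of shape $\lambda$. Let each entry below the top row jump by $\pm k$ at rate $1/k$ whenever the result is again a pattern. Put
\[
\gamma=2-2\cos\frac\pi T,\qquad D=\frac1T\sum_{i<j}(\lambda_i-\lambda_j).
\]
We show that the worst-case total variation distance from the uniform distribution satisfies
\begin{equation}\label{intro}
c\min\{1,\sqrt D\,e^{-\gamma t}\}\le d(t)\le C\sqrt D\,e^{-\gamma t}\qquad\text{for all }t\ge0,
\end{equation}
and also $d(t)\ge1-Ce^{2\gamma t}/D$. \emph{The constants $c$ and $C$ depend neither on $T$ nor on $\lambda$.} There is thus a cutoff exactly when $D\to\infty$, at time $(2\gamma)^{-1}\log D$ and with window $1/\gamma$.

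For the staircase $\lambda_i=T-i$, for instance, the cutoff is at $\pi^{-2}T^2\log T$. The monotone coupling bound is three times as large, and the crude spectral bound is of order $T^4$. Rectangular $\lambda$ give hexagons, and there we obtain the thresholds that Wilson conjectured in both total variation and separation. In a general region of bounded aspect ratio, we replace the constant $3/\pi^2$ in his upper bound by $1/\pi^2$, which is best possible.

Section \ref{s2} recalls the monotone eigenfunction method and proves the general bounds. Section \ref{s3} proves the Harnack inequality, first for the Luby--Randall--Sinclair chain and then for the Gibbs sampler, and derives the convergence bounds in each case. Section \ref{s4} describes what remains open. An estimate for the killed random walk is in the Appendix.

\section{Monotone Markov chains}\label{s2}

\subsection{Background}

Let $\X$ be a finite partially ordered set with least element $\bo$ and greatest element $\tp$. Let $(P_t)$ be the semigroup of an ergodic Markov chain $(X_t)$ on $\X$, in discrete or continuous time, which is reversible with respect to $\mu$. Write $p_t(x,y)=P_t(x,y)/\mu(y)$ and
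\[
d(t)=\max_x\|P_t(x,\cdot)-\mu\|_{\TV},\qquad \sep(t)=1-\min_{x,y}p_t(x,y).
\]
Both are nonincreasing in $t$. The norms $\|\cdot\|_p$ are those of $L^p(\mu)$. A sequence of chains has a \emph{cutoff} at $t_*$ if $d((1-\varepsilon)t_*)\to1$ and $d((1+\varepsilon)t_*)\to0$ for every $\varepsilon\in(0,1)$.

Fix a strictly increasing function $\Phi$ on $\X$, and put $R=\Phi(\tp)-\Phi(\bo)$. Define
\[
\|g\|_\Phi=\max_{x\prec y}\frac{|g(y)-g(x)|}{\Phi(y)-\Phi(x)},\qquad
\rho(x,y)=\min_z|\Phi(x)+\Phi(y)-2\Phi(z)|,
\]
where $z$ ranges over the states that lie above both $x$ and $y$, or below both. Passing through $z$, and then trying $z=\bo$ and $z=\tp$, we get
\begin{equation}\label{lip}
|g(x)-g(y)|\le\|g\|_\Phi\,\rho(x,y),\qquad\rho(x,y)\le R.
\end{equation}

The chain is monotone if $P_t$ preserves increasing functions. If it is monotone and $P_t\Phi=e^{-\gamma t}\Phi$, then $\|P_tg\|_\Phi\le e^{-\gamma t}\|g\|_\Phi$, because the functions $\|g\|_\Phi\Phi\pm g$ are increasing. Taking $g$ to be an indicator gives the upper bound of \cite{KM},
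\[
\|P_t(x,\cdot)-\mu\|_{\TV}\le c_1^{-1}e^{-\gamma t}\,\E\rho(x,Y),
\]
where $Y\sim\mu$ and $c_1$ is the smallest increment of $\Phi$. The next result shows that the same contraction for logarithms replaces the coefficient of $e^{-\gamma t}$ by a square root.

\subsection{Convergence of monotone Markov chains: General results}

\begin{thm}\label{upper}
Suppose there are $A\ge1$ and $\gamma,\eta,t_0>0$ such that, for all $f>0$ and $t\ge t_0$,
\begin{equation}\label{G}
\|\log P_tf\|_\Phi\le Ae^{-\gamma t}\min\{\|\log f\|_\Phi,\eta\}.
\end{equation}
Let $\tau$ be the least time with $\tau\ge t_0$ and $e^{2\gamma\tau}\ge3A^2$. Then the following hold for $t\ge t_0$ and $x,y\in\X$.
\begin{enumerate}
\item[(a)] $\|P_t(x,\cdot)-\mu\|_{\TV}\le\frac12Ae^{-\gamma t}\sqrt{\eta\,\E\rho(x,Y)}$, where $Y\sim\mu$.
\item[(b)] $|\log p_t(x,y)|\le A\eta Re^{-\gamma t}$.
\item[(c)] $\|P_tf\|_q\le\|f\|_p$ for all $f$, if $1<p<q<\infty$ and $A^2(q-1)\le(p-1)e^{2\gamma t}$.
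\item[(d)] In continuous time, with generator $\cL$, we have $\Ent_\mu(f^2)\le4\tau\,\mu(-f\cL f)$ for all $f$. Here $\Ent_\mu(g)=\mu(g\log g)-\mu(g)\log\mu(g)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $f$ decrease to the indicator of $x$ in \eqref{G}. By reversibility, $p_t(x,\cdot)$ is positive and $u=\log p_t(x,\cdot)$ satisfies $\|u\|_\Phi\le A\eta e^{-\gamma t}$. Since $\mu(e^u)=1$, we have $\min u\le0\le\max u$. So (b) follows from \eqref{lip}.

Taking $f=e^{\varepsilon g}$ and letting $\varepsilon\to0$ in \eqref{G} gives $\|P_tg\|_\Phi\le Ae^{-\gamma t}\|g\|_\Phi$. Now $P_tu(x)-\mu(u)$ is the sum of the two relative entropies between $P_t(x,\cdot)$ and $\mu$. By Pinsker's inequality,
\[
4\|P_t(x,\cdot)-\mu\|_{\TV}^2\le P_tu(x)-\mu(P_tu)\le A^2\eta e^{-2\gamma t}\,\E\rho(x,Y).
\]
This is (a).

For (c), by continuity we may assume $A^2(q-1)<(p-1)e^{2\gamma t}$. Let $f\ge0$ maximize $\|P_tf\|_q/\|f\|_p$. Then $f>0$: raising a zero value to $\varepsilon$ would increase the numerator by order $\varepsilon$ and the denominator by order $\varepsilon^p$. The Lagrange condition says that $f^{p-1}$ is proportional to $P_t[(P_tf)^{q-1}]$. Applying \eqref{G} twice,
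\[
(p-1)\|\log f\|_\Phi\le A^2e^{-2\gamma t}(q-1)\|\log f\|_\Phi .
\]
Hence $f$ is constant and the maximum is one.

Part (d) is a standard consequence of (c); compare \cite{DS}. We know that $P_\tau$ is a contraction from $L^2$ to $L^4$. Stein interpolation for the family $P_{z\tau}$, $0\le\operatorname{Re}z\le1$, gives $\|P_tf\|_{q(t)}\le\|f\|_2$ for $0\le t\le\tau$, where $1/q(t)=1/2-t/(4\tau)$. Differentiating at $t=0$ gives (d) for $f>0$. The general case follows by approximating $|f|$.
\end{proof}

\begin{thm}\label{lower}
Suppose that \eqref{G} holds, that $P_tg=e^{-\gamma t}g$, and that $\Var_xg(X_t)\le W$ for all $x$ and $t$. Then, for every $x$ with $g(x)\ne0$,
\begin{align}
\|P_t(x,\cdot)-\mu\|_{\TV}&\ge1-\frac{8We^{2\gamma t}}{g(x)^2},&&t\ge0,\label{low1}\\
\|P_t(x,\cdot)-\mu\|_{\TV}&\ge\frac{g(x)^2e^{-2\gamma t}}{2e^{2\gamma\tau}W\sqrt{\exp(A\eta Re^{-2\gamma t})-1}},&&t\ge t_0.\label{low2}
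\end{align}
\end{thm}

\begin{proof}
We have $\mu(g)=0$ and, letting $t\to\infty$, $\|g\|_2^2\le W$. Chebyshev's inequality at the threshold $g(x)e^{-\gamma t}/2$ gives \eqref{low1}.

Put $h=p_t(x,\cdot)-1$. By H\"older's inequality,
\[
|g(x)|e^{-\gamma t}=|\mu(hg)|\le\|h\|_{4/3}\|g\|_4\le\|h\|_1^{1/2}\|h\|_2^{1/2}\|g\|_4.
\]
Theorem \ref{upper}(c) gives $\|g\|_4=e^{\gamma\tau}\|P_\tau g\|_4\le e^{\gamma\tau}\sqrt W$. Theorem \ref{upper}(b) bounds $\|h\|_2^2=p_{2t}(x,x)-1$. Solving for $\|h\|_1$ gives \eqref{low2}.
\end{proof}

\begin{rem}
The bound \eqref{low1} is Wilson's second moment method. Applying a Lipschitz contraction to the Euler--Lagrange equation of a functional inequality, as in part (c), is an idea of Caputo, M\"unch and Salez \cite{CMS}. They use it for entropy, under a sectional curvature condition. The main work below is the proof of \eqref{G}.
\end{rem}

\section{Applications}\label{s3}

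\subsection{The Luby--Randall--Sinclair chain}\label{s31}

Consider a tileable, simply connected region of the triangular lattice, drawn so that one family of edges is vertical and of unit length. Its \emph{sites} are the midpoints $(s,z)$ of its vertical edges. Here $s\in\{0,\dots,T\}$ is the column and $z\in[0,H]$ is the height. We take $T\ge2$ and $H\ge1$ to be integers with $H\le\kappa T$, where $\kappa\ge1$. \emph{From now on, $c$ and $C$ denote positive constants that depend only on $\kappa$.} Every region is covered, with $\kappa=1$ and $T$ of the order of its diameter, since some columns may be empty.

Following the lozenges that have vertical sides turns a tiling into a family of vertex-disjoint paths with prescribed endpoints \cite{LRS,W}. A path moves one column to the right at each step and changes its height by $\pm\frac12$. Unoccupied sites are called \emph{vacancies}. Let $\X$ be the set of these families and let $\mu$ be uniform on $\X$.

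An internal vertex of a path is a \emph{valley} if both its neighbours are higher, and a \emph{peak} if both are lower. A \emph{flip} $x\to x'$ at $(s,z)$ raises a valley from $(s,z)$ to the vacancy $(s,z+1)$. Order $\X$ by comparing the heights of corresponding vertices. It is well known that $\X$ is a lattice, and that if $x\prec x'$ then $x'$ is reached from $x$ by flips \cite{T,LRS}.

If there are $k$ consecutive valleys directly below a vacancy, the chain raises them all by one at rate $1/k$. If there are $k$ consecutive peaks directly above a vacancy, it lowers them all by one at rate $1/k$. In either case the vacancy jumps a distance $k$ in its column. The sites to which a vacancy can jump, together with its own site, form its \emph{interval}. Jumps within that column do not change the interval. The generator $\cL$ is symmetric, and $P_t=e^{t\cL}$.

Let $S_s$ be the sum of the heights of the path vertices in column $s$, and set
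\[
\sigma_s=\sin\frac{\pi s}T,\qquad\gamma=2-2\cos\frac\pi T,\qquad\Phi=\sum_s\sigma_s\,(S_s-\mu(S_s)).
\]
Then $4/T^2\le\gamma\le\pi^2/T^2$. A flip in column $s$ increases $\Phi$ by $\sigma_s$, so $\|g\|_\Phi$ is the largest value of $|g(x')-g(x)|/\sigma_s$ over all flips. Let $V$ be the number of flips that lead from $\bo$ to $\tp$, and put
\[
D=V/T .
\]
Note that $R\le V$. We write $\Delta\varphi_s=\varphi_{s+1}-2\varphi_s+\varphi_{s-1}$.

The \emph{Gelfand--Tsetlin case} is that in which $N$ paths run from arbitrary sites of column $0$ to arbitrary sites of column $T$, with no other constraint. Here $[0,H]$ must contain all the heights that they can reach. Interlacing sequences of partitions $\nu=\lambda^0,\lambda^1,\dots,\lambda^T=\lambda$ are of this kind. The $i$th path, for $i\le\lambda_1$, has height $(\lambda^s)'_i-i-s/2$ in column $s$, up to a common shift; the prime denotes the conjugate partition. The moves change one part of one $\lambda^s$ by $\pm k$ at rate $1/k$. If $\nu$ is empty, one can take $H=\lambda_1+T$, and
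\[
V=\sum_{s=1}^{T-1}\sum_{i\le s}(\lambda_i-\lambda_{T+1-i})=\sum_{i<j}(\lambda_i-\lambda_j).
\]

We first record how a flip changes the available moves.

\begin{lem}\label{local}
Let $x\to x'$ be a flip at $(s,z)$, and put $y=z+\frac12$.
\begin{enumerate}
\item[(i)] The vacancy displaced by the flip has the same interval in $x$ and in $x'$.
\item[(ii)] In each of the columns $s\pm1$, at most one interval changes from $x$ to $x'$. It either gains $y$ as its lowest site, or loses $y$ as its highest site. In the Gelfand--Tsetlin case exactly one interval changes, unless the column is $0$ or $T$.
\item[(iii)] All other intervals are unchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Within column $s$, the flip is a jump of one vacancy inside its interval. A vacancy below cannot jump up to height $z$ in either state, since neither state has a peak there. Similarly, a vacancy above cannot jump down to height $z+1$.

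Outside column $s$, the only vertices whose type can change are the two neighbours $(s',y)$, $s'=s\pm1$, of the flipped vertex. Suppose that $(s',y)$ is internal. If its other neighbour is higher, it becomes a valley in $x'$. If its other neighbour is lower, it ceases to be a peak. In the first case $(s',y-1)$ is not a valley of $x'$, because $(s,z)$ is vacant in $x'$. So the only possible new jump is one down to $y$. In the second case $(s',y+1)$ is not a peak of $x$, because $(s,z+1)$ is vacant in $x$. So the only possible lost jump is one up to $y$.

By disjointness, an internal vertex directly above a valley is itself a valley. In the Gelfand--Tsetlin case every run of valleys therefore ends at a vacancy, and so does every run of peaks. Hence the jump in question exists.
\end{proof}

For real numbers $b=(b_s)_{0<s<T}$, say that $f>0$ satisfies $\mathcal H(b)$ if
\begin{equation}\label{Hb}
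\frac{f(x')}{f(x)}\le1+\frac1{z+b_s}\qquad\text{for every flip $x\to x'$ at $(s,z)$ with }z+b_s>0 .
\end{equation}
There is an equivalent form. Fix a state and a vacancy in column $s$, and let $g(u)$ be the value of $f$ after that vacancy jumps to height $u$. Then $\mathcal H(b)$ says that, for each such choice,
\begin{equation}\label{Hb2}
u\mapsto(u+b_s)_+\,g(u)\quad\text{is nondecreasing on the interval of the vacancy.}
\end{equation}
The next lemma is the key computation. The linear weights in \eqref{Hb2} make the resulting bound independent of the lengths of the intervals.

\begin{lem}\label{touch}
Suppose that $f$ satisfies $\mathcal H(b)$, with equality for a flip $x\to x'$ at $(s,z)$, where $z+b_s>0$. Put $y=z+\frac12$ and $m=y+b_s$, and assume that $y+b_{s\pm1}>0$. Then
\begin{equation}\label{key}
\frac{\cL f(x')}{f(x')}-\frac{\cL f(x)}{f(x)}\le\sum_\pm\frac1{y+b_{s\pm1}}-\frac2m-\frac1{2m(m^2-\frac14)},
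\end{equation}
where terms for the columns $0$ and $T$ are omitted.

In the Gelfand--Tsetlin case with all $b_s>0$, the same statement holds with the inequalities in \eqref{Hb} and \eqref{key} reversed.
\end{lem}

\begin{proof}
We split the left side of \eqref{key} into three kinds of jump, using Lemma \ref{local}.

(I) \emph{Jumps of the displaced vacancy.} It is at height $z+1$ in $x$ and at height $z$ in $x'$. Put $a=z+b_s$, and scale $f$ so that $ag(z)=(a+1)g(z+1)=1$. These jumps contribute
\[
\sum_{u\ne z}\frac{ag(u)-1}{|u-z|}-\sum_{u\ne z+1}\frac{(a+1)g(u)-1}{|u-z-1|}.
\]
For $k\ge1$, the two terms with $u=z+1+k$ add up to
\[
\frac{1-(u+b_s)g(u)}{k(k+1)},
\]
and the two terms with $u=z-k$ add up to
\[
\frac{(u+b_s)g(u)-1}{k(k+1)}.
\]
Both expressions are nonpositive by \eqref{Hb2}. The terms with $u\in\{z,z+1\}$ give
\[
-\frac1a-\frac1{a+1}=-\frac2m-\frac1{2m(m^2-\frac14)}.
\]

(II) \emph{The jump gained or lost in a column $s'=s\pm1$.} Suppose that in $x'$ a vacancy at $u>y$ has gained the jump to $y$. By \eqref{Hb2} for this vacancy, the contribution is
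\[
\frac1{u-y}\Big(\frac{g(y)}{g(u)}-1\Big)\le\frac1{u-y}\Big(\frac{u+b_{s'}}{y+b_{s'}}-1\Big)=\frac1{y+b_{s'}}.
\]
Suppose instead that a vacancy at $u<y$ can jump to $y$ in $x$ only. The contribution is then
\[
\frac1{y-u}\Big(1-\frac{g(y)}{g(u)}\Big)\le\frac1{y-u}\Big(1-\frac{u+b_{s'}}{y+b_{s'}}\Big)=\frac1{y+b_{s'}}.
\]

(III) \emph{All other jumps.} Each has the same rate in $x$ and in $x'$, and leads to states $\tilde x$ and $\tilde x'$ that again differ by a flip at $(s,z)$. Since $f(\tilde x')/f(\tilde x)\le f(x')/f(x)$, we have $f(\tilde x')/f(x')-f(\tilde x)/f(x)\le0$.

Adding the three contributions proves \eqref{key}. Under the reversed hypothesis the function in \eqref{Hb2} is nonincreasing, so each inequality above is reversed. In the Gelfand--Tsetlin case the terms in (II) are always present, and the last claim follows.
\end{proof}

\begin{thm}[Harnack inequality]\label{harnack}
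Consider any region as above. Let $f>0$ and $f_t=P_tf$.
\begin{enumerate}
\item[(a)] If $x\to x'$ is a flip at $(s,z)$ and $\sqrt t>H-z$, then
\[
\frac{f_t(x')}{f_t(x)}\le1+\frac1{\sqrt t-H+z}.
\]
\item[(b)] Let $\varphi\ge0$ solve the heat equation $\dot\varphi_s=\Delta\varphi_s$ with $\varphi_0=\varphi_T=0$. If
\[
\frac{f_t(x')}{f_t(x)}\le1+\frac{\varphi_s(t)}{1+z\varphi_s(t)}
\]
holds for all flips at $t=0$, then it holds for all flips at every $t\ge0$.
\item[(c)] Condition \eqref{G} holds with $\eta=1/T$, $t_0=(H+T)^2+T^2$ and $A=12\kappa e^{\pi^2(1+\kappa)^2}$.
\end{enumerate}
\end{thm}

\begin{proof}
Both (a) and (b) assert that $f_t$ satisfies $\mathcal H(b(t))$, for a suitable $b(t)$. For each flip, consider
\[
f_t(x)-(z+b_s(t))_+\,(f_t(x')-f_t(x)).
\]
These finitely many quantities are continuous in $t$, and $\mathcal H(b(t))$ says that they are nonnegative. Suppose that they are all positive at time $0$, and that one of them first vanishes at $t>0$. At that time $\mathcal H(b)$ holds, with equality for a flip having $z+b_s>0$. Moreover
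\begin{equation}\label{first}
\frac{\cL f_t(x')}{f_t(x')}-\frac{\cL f_t(x)}{f_t(x)}=\frac d{dt}\log\frac{f_t(x')}{f_t(x)}\ge\frac d{dt}\log\Big(1+\frac1{z+b_s}\Big)=-\frac{\dot b_s}{m^2-\frac14}.
\end{equation}
We show that this contradicts \eqref{key}.

For (a), take $b_s(t)=\sqrt t-H$ for every $s$. At time $0$ we have $z+b_s<0$ for every flip, so the quantities above are positive. At the first vanishing time, \eqref{key} and \eqref{first} give $\dot b_s\ge1/(2m)$. This is impossible, because $\dot b_s=1/(2\sqrt t)$ and $m=y-H+\sqrt t<\sqrt t$.

For (b), add $\varepsilon$ to $\varphi_s(0)$ for $0<s<T$, and let $\varepsilon\downarrow0$ at the end. We may thus assume that the initial inequalities are strict and that $\varphi_s>0$ for $0<s<T$. Take $b_s=1/\varphi_s$. The function $\varphi\mapsto\varphi/(1+y\varphi)$ is concave and vanishes at $0$. Hence
\[
\sum_\pm\frac1{y+b_{s\pm1}}-\frac2m\le\frac{b_s^2\Delta\varphi_s}{m^2}.
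\]
Also $-\dot b_s=b_s^2\Delta\varphi_s$. So \eqref{key} and \eqref{first} give
\[
\frac{b_s^2\Delta\varphi_s}{m^2-\frac14}\le\frac{b_s^2\Delta\varphi_s}{m^2}-\frac1{2m(m^2-\frac14)},
\]
that is, $b_s^2\Delta\varphi_s\le-2m$. But $\Delta\varphi_s\ge-2\varphi_s$, so $b_s^2\Delta\varphi_s\ge-2b_s>-2m$.

For (c), it is enough to bound $f_t(x')/f_t(x)$ from above. The bound from below follows on reflecting the region by $z\mapsto H-z$. At time $t_1=(H+T)^2$, part (a) gives the hypothesis of (b) with $\varphi_s=1/T$. By (b) and the lemma in the Appendix,
\[
\|\log f_t\|_\Phi\le\frac3Te^{-\gamma(t-t_1)}\le\frac A{4\kappa T}e^{-\gamma t},\qquad t\ge t_0.
\]
Put $\ell=\|\log f\|_\Phi$. If $\ell\ge1/(4\kappa T)$, this proves \eqref{G}. Otherwise $4\ell H\le1$, and with $\varphi_s=4\ell\sigma_s$ we have
\[
e^{\ell\sigma_s}\le1+2\ell\sigma_s\le1+\frac{\varphi_s}{1+z\varphi_s}.
\]
Since $\Delta\sigma=-\gamma\sigma$, part (b) gives $\|\log f_t\|_\Phi\le4\ell e^{-\gamma t}$.
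\end{proof}

\begin{rem}
Part (a) is in the spirit of the gradient estimate of Li and Yau \cite{LiY}, and the proof is a two-point maximum principle of the kind used in \cite{AC}. Equality in \eqref{Hb} corresponds to the product of the factors $z+b_s$ over all path vertices. Related linear weights occur in the tiling measures of \cite{BGR} and in the dynamic exclusion processes of \cite{B}.
\end{rem}

\subsubsection{Bounds in an arbitrary region}

In Theorem \ref{harnack}(c) we have $\eta R\le D$ and $\tau\le CT^2$. Theorem \ref{upper} therefore gives the following.

\begin{thm}\label{general}
In every region as above, for all $x,y\in\X$ and $t\ge(H+T)^2+T^2$,
\begin{gather*}
\|P_t(x,\cdot)-\mu\|_{\TV}\le Ce^{-\gamma t}\sqrt{\E\rho(x,Y)/T}\le C\sqrt D\,e^{-\gamma t},\\
|\log p_t(x,y)|\le CDe^{-\gamma t}.
\end{gather*}
For the same $t$, we have $\|P_tf\|_q\le\|f\|_p$ whenever $1<p<q$ and $q-1\le c(p-1)e^{2\gamma t}$. Moreover, for all $f$,
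\begin{equation}\label{lsi}
\Ent_\mu(f^2)\le CT^2\mu(-f\cL f).
\end{equation}
\end{thm}

\subsubsection{Matching bounds for Gelfand--Tsetlin patterns}

The eigenfunction in the next proposition is Wilson's. His lower bound uses the worst-case variance of one step, which long jumps make too large. We use instead an exact identity for the sum of the squared heights. Let $Q_s$ denote this sum over the path vertices in column $s$.

\begin{prop}\label{eig}
In the Gelfand--Tsetlin case with $|\X|\ge2$, we have $P_t\Phi=e^{-\gamma t}\Phi$, and $\Var_x\Phi(X_t)\le4HR$ for all $x$ and $t$. Moreover $D\ge\frac12$ and $cV\le R\le V$.
\end{prop}

\begin{proof}
Each valley is the lowest vertex of exactly one upward move, which raises $S_s$ by $k$ at rate $1/k$. Each peak is likewise the highest vertex of exactly one downward move. Hence $\cL S_s$ is the number of valleys in column $s$ minus the number of peaks, and this equals $\Delta S_s$. Since $S_0$ and $S_T$ are constant, $\cL\Phi=-\gamma\Phi$.

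Let $r_s=S_s(\tp)-S_s(\bo)$. Then $\Delta r_s=\cL S_s(\tp)-\cL S_s(\bo)\le0$. So $r$ is concave and integer valued, vanishes at $0$ and $T$, and is not identically zero. Consequently
\begin{equation}\label{concave}
r_s\ge1\quad\text{and}\quad r_s\ge\frac{\min(s,T-s)}T\max r\qquad(0<s<T).
\end{equation}
Since $V=\sum r_s$ and $R=\sum\sigma_sr_s$, the claims about $D$ and $R$ follow.

Let $\Gamma_s$ be the sum of the lengths $k$ of all the moves available in column $s$. This is the rate of quadratic variation of $S_s$. The move attached to a valley at height $z$ changes $Q_s$ by $2zk+k^2$, and so contributes $2z+k$ to $\cL Q_s$. A peak contributes $-2z+k$. On the other hand, a vertex at height $z$ contributes $2z+\frac12$ to $\Delta Q_s$ if it is a valley, $-2z+\frac12$ if it is a peak, and $\frac12$ otherwise. Therefore
\[
\cL Q_s=\Delta Q_s-\tfrac12N+\Gamma_s .
\]
Put $\Gamma=\sum\sigma_s\Gamma_s$. After adding a suitable constant to $\Psi=\sum\sigma_sQ_s$, we obtain $(\cL+\gamma)\Psi=\Gamma$.

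The state $\bo$ has no peaks. Summing over its valleys gives
\[
0\le\cL\Psi(\bo)-\Gamma(\bo)\le2H\cL\Phi(\bo)\le2H\gamma R,
\]
so that $-2HR\le\Psi(\bo)\le0$. A flip in column $s$ increases $\Psi$ by at most $2H\sigma_s$. Hence $|\Psi|\le2HR$ everywhere. Finally, $e^{\gamma t}\Phi(X_t)$ is a martingale and $\sigma_s^2\le\sigma_s$, so
\begin{align*}
\Var_x\Phi(X_t)&\le\int_0^te^{-2\gamma(t-r)}P_r\Gamma(x)\,dr\le\int_0^te^{-\gamma(t-r)}P_r(\cL+\gamma)\Psi(x)\,dr\\
&=P_t\Psi(x)-e^{-\gamma t}\Psi(x)\le4HR.\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{match}
In the Gelfand--Tsetlin case with $|\X|\ge2$, for all $t\ge0$,
\begin{gather}
c\min\{1,\sqrt D\,e^{-\gamma t}\}\le d(t)\le C\sqrt D\,e^{-\gamma t},\qquad d(t)\ge1-\frac{Ce^{2\gamma t}}D,\label{m1}\\
1-\exp(-cDe^{-\gamma t})\le\sep(t)\le CDe^{-\gamma t}.\label{m2}
\end{gather}
Hence a sequence of such chains, with $\kappa$ fixed, has a cutoff if and only if $D\to\infty$. The cutoff is then at $(2\gamma)^{-1}\log D$ in total variation and at $\gamma^{-1}\log D$ in separation. In both cases the window is of order $1/\gamma$.
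\end{thm}

\begin{proof}
For $t\ge t_0$ the upper bounds follow from Theorem \ref{general}. For $t<t_0$ they hold after enlarging $C$, because $D\ge\frac12$ and $\gamma t_0\le C$.

Choose $x\in\{\bo,\tp\}$ with $|\Phi(x)|\ge R/2$, and apply Theorem \ref{lower} with $g=\Phi$ and $W=4HR$. Then $g(x)^2/W\ge cD$, and \eqref{low1} gives the last inequality in \eqref{m1}. Let $t_*$ be the least time $t\ge t_0$ with $De^{-2\gamma t}\le1$. For $t\ge t_*$, \eqref{low2} gives $d(t)\ge c\sqrt De^{-\gamma t}$. Since $De^{-2\gamma t_*}\ge c$, we also have $d(t)\ge d(t_*)\ge c$ for $t\le t_*$. This proves \eqref{m1}.

For the lower bound in \eqref{m2} we use the reversed form of Lemma \ref{touch}. Put
\[
\alpha_0=\frac1{2H+T},\qquad\alpha(t)=\frac{\alpha_0}{2e^{\gamma t}-1},\qquad\varphi_s=\alpha\sigma_s,\qquad b_s=\frac1{\varphi_s}-H>0.
\]
Since $\alpha_0^2\le\gamma$, we have $\dot\alpha=-\gamma\alpha-\gamma\alpha^2/\alpha_0\le-\gamma\alpha-\alpha^3$. Hence $\dot\varphi_s\le-\gamma\varphi_s-\varphi_s^3$. Let $f$ be proportional to $e^{M\Phi}$, with $\mu(f)=1$ and $M$ so large that
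\begin{equation}\label{rev}
\frac{f_t(x')}{f_t(x)}>1+\frac1{z+b_s(t)}\qquad\text{for all flips}
\end{equation}
holds at $t=0$. We claim that it holds for all $t$.

Suppose that equality first occurs at some time, for a flip at $(s,z)$. Write $h=H-y$, which lies in $(0,H)$. Then $m=1/\varphi_s-h>1/(2\varphi_s)$. The function $\varphi\mapsto\varphi/(1-h\varphi)$ is convex on $[0,\alpha_0]$ and vanishes at $0$, and $\Delta\varphi_s=-\gamma\varphi_s$. Therefore the reversed form of \eqref{key} gives
\[
\frac d{dt}\log\frac{f_t(x')}{f_t(x)}\ge-\frac\gamma{\varphi_sm^2}-\frac1{2m(m^2-\frac14)}>-\frac{\gamma/\varphi_s+\varphi_s}{m^2-\frac14}\ge-\frac{\dot b_s}{m^2-\frac14}.
\]
The last expression is the logarithmic derivative of the right side of \eqref{rev}. This is impossible at a first time of equality, and the claim follows.

The right side of \eqref{rev} is at least $1+\varphi_s\ge e^{\varphi_s/2}$. So $\log f_t-\alpha\Phi/2$ is increasing, and its value at $\bo$ is at most its mean. Its mean is at most $0$ by Jensen's inequality. Since $f_t(\bo)$ is an average of the values $p_t(x,\bo)$,
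\[
\min_xp_t(x,\bo)\le f_t(\bo)\le\exp\big(-\tfrac12\alpha(t)|\Phi(\bo)|\big).
\]
After reflecting the region if necessary, $|\Phi(\bo)|\ge R/2\ge cV$. Also $\alpha(t)\ge ce^{-\gamma t}/T$. This proves \eqref{m2}.

If $D\to\infty$, the statements about cutoff are immediate from \eqref{m1} and \eqref{m2}. If $D$ is bounded along a subsequence, then $d(t)$ and $\sep(t)$ are comparable to $e^{-\gamma t}$ along it, and there is no cutoff.
\end{proof}

\begin{rem}
(1) By \eqref{m1} the spectral gap is exactly $\gamma$, so the order $T^2$ in \eqref{lsi} cannot be improved.

(2) From an arbitrary starting point $x$, Theorems \ref{lower} and \ref{general} give, for $t\ge t_0$,
\[
1-\frac{CT^2De^{2\gamma t}}{\Phi(x)^2}\le\|P_t(x,\cdot)-\mu\|_{\TV}\le Ce^{-\gamma t}\sqrt{\E\rho(x,Y)/T}.
\]
In particular, the cutoff has the same location and window from every $x$ for which $|\Phi(x)|$ is of order $V$.

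(3) Wilson works with the discrete-time chain $K=I+\cL/(2v)$, where $v$ is the number of internal path vertices. Its eigenvalues lie in $[0,1]$, and $(1-\theta/(2v))^n\le e^{-\theta n/(2v)}$ for each eigenvalue $\theta$ of $-\cL$. So its worst-case $L^2$ and $L^\infty$ distances after $n$ steps are at most those of $P_t$ at $t=n/(2v)$. These are controlled by the bound on $\log p_t$ in Theorem \ref{general}. Conversely, $P_{t+T^2}$ is a Poisson mixture of powers of $K$. By Chebyshev's inequality, the total variation and separation distances of $K^n$ are at least those of $P_{t+T^2}$, minus $(t+T^2)/(2vT^4)$. Thus our bounds on mixing times, and the cutoffs with their windows, hold for $K$ with time multiplied by $2v$.
\end{rem}

\begin{eg}
For the hexagon with sides $a_1,a_2,a_3$, we have $T=a_2+a_3$ and $V=a_1a_2a_3$. Theorem \ref{match} applies whenever $a_1=O(a_2+a_3)$. The case $a_1=1$ is exclusion on a segment, where we recover the cutoff of \cite{L}. For the regular hexagon of side $\ell$, we have $v=\ell(2\ell-1)$ and $D=\ell^2/2$. The total variation and separation mixing times of $K$ are then
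\[
\frac{16}{\pi^2}\ell^4\log\ell+O(\ell^4)\qquad\text{and}\qquad\frac{32}{\pi^2}\ell^4\log\ell+O(\ell^4).
\]
The leading terms are those conjectured in \cite[Table 1]{W}.
\end{eg}

\begin{eg}
In an arbitrary region, $V\le vH$, so $D\le\kappa v$. The total variation mixing time of $K$ is therefore at most $\pi^{-2}vT^2(\log v+O(1))$. The corresponding constant in \cite{W} is $3/\pi^2$, and the regular hexagon shows that $1/\pi^2$ is optimal.
\end{eg}

\subsection{The two-component Gibbs sampler}\label{s32}

Keep the notation of Section \ref{s31}, and let $T\ge3$. Two states that agree outside one column are joined, through their minimum, by flips in that column. So given the other columns, the vacancies of a column are independent under $\mu$ and uniform on their intervals. Columns of the same parity are independent given the rest.

Let $\Pi_0$ resample all even columns in this way, and let $\Pi_1$ resample all odd columns. The Gibbs sampler alternates between the two. We take as one step the reversible kernel $G=\Pi_0\Pi_1\Pi_0$, so that $G^n=(\Pi_0\Pi_1)^n\Pi_0$. Put $\beta=\cos(\pi/T)$.

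The weights must now be quadratic. For a flip at $(s,z)$ we again write $y=z+\frac12$, and we replace \eqref{Hb} by
\begin{equation}\label{Hg}
\frac{f(x')}{f(x)}\le\frac{y+b_s+1}{y+b_s-1}\qquad\text{whenever }y+b_s>1.
\end{equation}

\begin{lem}\label{half}
Suppose that $f>0$ satisfies \eqref{Hg} in the columns of parity $j$. Let $s$ have the other parity, and suppose that every flip in column $s$ multiplies $f$ by at most $M$. If $x\to x'$ is a flip at $(s,z)$ with $y+b_{s\pm1}>\frac12$, then
\[
\frac{\Pi_jf(x')}{\Pi_jf(x)}\le M\prod_\pm\frac{y+b_{s\pm1}+\frac12}{y+b_{s\pm1}-\frac12},
\]
where factors for the columns $0$ and $T$ are omitted.
\end{lem}

\begin{proof}
Both $\Pi_jf(x)$ and $\Pi_jf(x')$ are averages over products of intervals, and these products differ as described in Lemma \ref{local}. We pass from the first average to the second in three stages. First we delete the lost sites. Then we perform the flip, which costs a factor of at most $M$. Then we add the gained sites. At each stage we average over valid states only. It remains to bound the effect of changing one interval, with the other vacancies held fixed.

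Let $b$ be the parameter of the column concerned, let $g$ be as in \eqref{Hb2}, and put $w(u)=1/((u+b)^2-\frac14)$. By \eqref{Hg}, the ratio $g/w$ is nondecreasing where $u+b>\frac12$. Suppose that the interval lies in this range. Then adding a lowest site, or deleting the highest site, multiplies the average of $g$ by no more than it multiplies the average of $w$. By telescoping, the average of $w$ over $\{l,l+1,\dots,l'\}$ is
\[
\frac1{(l+b-\frac12)(l'+b+\frac12)}.
\]
So adding $y$ at the bottom, or deleting $y$ from the top, costs a factor of at most $(y+b+\frac12)/(y+b-\frac12)$.

The only other possibility is that $y$ is deleted from the top of an interval whose lowest site $l$ has $l+b\le\frac12$. As $g>0$, the factor is then at most $1+1/(y-l)$. This obeys the same bound, because $y-l\ge y+b-\frac12$.
\end{proof}

\begin{thm}\label{gibbs}
In every region as above, the semigroup $(G^n)$ satisfies \eqref{G}, with $\beta^2$ in place of $e^{-\gamma}$, and with $\eta=1/T$, $t_0=(H+T)^2+T^2$ and $A\le C$.
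\end{thm}

\begin{proof}
Put $f_0=\Pi_0f$, $f_1=\Pi_1f_0$, $f_2=\Pi_0f_1$ and so on, so that $G^nf=f_{2n}$. Each $f_k$ depends only on the columns that are resampled next. Lemma \ref{half} therefore applies to it with $M=1$. As before, by reflection it suffices to bound ratios from above.

Suppose that $f_k$ satisfies \eqref{Hg} with all $b_s$ equal to $b\ge1-H$. For $m=y+b>\frac12$,
\[
\Big(\frac{m+\frac12}{m-\frac12}\Big)^2=\frac{m'+1}{m'-1},\qquad\text{where }m'=m+\frac1{4m}.
\]
Since $m<H+b$, the function $f_{k+1}$ satisfies \eqref{Hg} with $b$ replaced by $b+1/(4(H+b))$. The increment is at most $\frac14$, so the lemma is needed only when $m>\frac34$. Thus $(H+b)^2$ increases by at least $\frac12$ at each stage. For $b=1-H$ the condition \eqref{Hg} is empty. Hence, whatever $f$ is, \eqref{Hg} holds with $b=T$ when $k=2(H+T)^2$.

Next suppose that $f_k$ satisfies \eqref{Hg} with $b_s=1/\varphi_s$, where $0<\varphi_s\le\frac12$ for $0<s<T$. Set $\varphi_0=\varphi_T=0$ and $\psi(\varphi)=\varphi/(1+y\varphi)$. Then \eqref{Hg} says that the logarithm of the ratio is at most $2\operatorname{artanh}\psi(\varphi_s)$, and this is at most $3\varphi_s$. The function $\operatorname{artanh}$ is superadditive and $\psi$ is concave. So by Lemma \ref{half}, the logarithm of the ratio for $f_{k+1}$ is at most
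\[
\sum_\pm2\operatorname{artanh}\frac{\psi(\varphi_{s\pm1})}2\le2\operatorname{artanh}\psi\Big(\frac{\varphi_{s-1}+\varphi_{s+1}}2\Big).
\]
Thus \eqref{Hg} propagates when $\varphi$ is replaced by $(I+\frac12\Delta)\varphi$. Starting from $\varphi_s=1/T$ at $k=2(H+T)^2$ and using the Appendix, we obtain
\[
\|\log G^nf\|_\Phi\le C\beta^{2n}/T,\qquad n\ge t_0.
\]
This proves \eqref{G} if $\ell=\|\log f\|_\Phi\ge1/(8H)$.

If $0<\ell<1/(8H)$, then $f$ satisfies \eqref{Hg} with $\varphi=\ell\sigma$. Lemma \ref{half}, with $M=e^{\ell\sigma_s}$, shows that a flip in column $s$ multiplies $f_0$ by at most $e^{4\ell\sigma_s}$. So $f_0$ satisfies \eqref{Hg} with $\varphi=4\ell\sigma$. Since $(I+\frac12\Delta)\sigma=\beta\sigma$, it follows that $\|\log G^nf\|_\Phi\le12\ell\beta^{2n}$.
\end{proof}

\subsubsection{Bounds on total variation distance}

By Theorem \ref{gibbs}, parts (a)--(c) of Theorem \ref{upper} apply to the Gibbs sampler in every region. In the Gelfand--Tsetlin case the bound is again sharp.

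\begin{thm}\label{gibbsmatch}
In the Gelfand--Tsetlin case with $|\X|\ge2$, the Gibbs sampler satisfies, for all $n\ge0$,
\[
c\min\{1,\sqrt D\,\beta^{2n}\}\le d(n)\le C\sqrt D\,\beta^{2n},\qquad d(n)\ge1-\frac C{D\beta^{4n}}.
\]
With $\kappa$ fixed, it has a cutoff if and only if $D\to\infty$. The cutoff is then at $T^2\log D/(2\pi^2)$ steps, with a window of order $T^2$.
\end{thm}

\begin{proof}
Consider a vacancy with interval $\{l,\dots,l+k\}$. The $k$ path vertices in this interval have their neighbours, on both sides, at the heights $l+\frac12,\dots,l+k-\frac12$. The resampled vacancy has variance $k(k+2)/12$. Every peak or valley lies in such an interval. Summing over the intervals and the remaining vertices gives, for $0<s<T$ of parity $j$,
\[
\Pi_jS_s=\frac{S_{s-1}+S_{s+1}}2,\qquad\Pi_jQ_s=\frac{Q_{s-1}+Q_{s+1}}2-\frac N4+2U_s,
\]
where $U_s$ is the conditional variance of $S_s$ given the other columns.

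Let $\Phi_j$, $\Psi_j$ and $\Theta_j$ be the sums of $\sigma_s(S_s-\mu(S_s))$, $\sigma_sQ_s$ and $\sigma_sU_s$ over the columns of parity $j$. Since $\beta<1$, we can add constants to $\Psi_0$ and $\Psi_1$ so that
\[
\Pi_j\Phi_j=\beta\Phi_{1-j},\qquad\Pi_j\Psi_j=\beta\Psi_{1-j}+2\Theta_j.
\]
In particular $G\Phi_1=\beta^2\Phi_1$.

We next bound $\Psi_1$. In $\bo$ every vacancy is at the top of its interval. An interval of $k+1$ sites therefore contributes $k/2$ to $\Pi_jS_s-S_s$. It contributes an amount between $0$ and $Hk$ to each of $\Pi_jQ_s-Q_s$ and $2U_s$. Hence the numbers $\varepsilon_j=\Psi_j(\bo)-\beta\Psi_{1-j}(\bo)$ satisfy
\[
|\varepsilon_0|+|\varepsilon_1|\le2H\sum_j(\Pi_j\Phi_j-\Phi_j)(\bo)=2H(1-\beta)|\Phi(\bo)|.
\]
It follows that $|\Psi_1(\bo)|=|\varepsilon_1+\beta\varepsilon_0|/(1-\beta^2)\le2HR$, and so $|\Psi_1|\le4HR$ everywhere.

Let $Z_0=x,Z_1,Z_2,\dots$ be the states after successive applications of $\Pi_0,\Pi_1,\Pi_0,\dots$, and read the subscripts of $\Phi$, $\Psi$ and $\Theta$ modulo $2$. Then $\Phi_1(X_n)=\Phi_1(Z_{2n})$, and $\beta^{-k}\Phi_{k+1}(Z_k)$ is a martingale. Therefore
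\begin{align*}
\Var_x\Phi_1(X_n)&\le\sum_{k<2n}\beta^{2n-1-k}\,\E\Theta_k(Z_k)\\
&=\tfrac12\big(\E\Psi_1(Z_{2n})-\beta^{2n}\Psi_1(x)\big)\le4HR.
\end{align*}
By \eqref{concave}, $\Phi_1(\tp)-\Phi_1(\bo)\ge cV$. The proof of \eqref{m1} now applies with $g=\Phi_1$, and with Theorem \ref{gibbs} in place of Theorem \ref{harnack}.
\end{proof}

\section{Discussion}\label{s4}

For both chains, the heat equation that governs the monotone eigenfunction also governs the logarithmic gradient of the transition density. This is what turns the eigenfunction bounds into matching ones. The argument uses only the local rule of the dynamics, and for that reason the constants are uniform over boundary conditions. They are large, and we have not tried to optimize them.

Two questions remain open. First, outside the Gelfand--Tsetlin case the boundary can block moves, and $\Phi$ need not be an eigenfunction. We prove the upper bounds and the functional inequalities there, but we do not prove cutoff. Second, the initial regularization in Theorem \ref{harnack}(a) takes time of order $H^2$, which is why we assume $H\le\kappa T$. Much taller regions need a different initial estimate, as do their continuous limits, the Gelfand--Tsetlin polytopes.

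\appendix
\section*{Appendix}
\newtheorem*{lemA}{Lemma}

\begin{lemA}
Let $\Delta$ act on $\{1,\dots,T-1\}$ with zero boundary values. If $t\ge T^2$, then $(e^{t\Delta}\mathbf 1)_s\le3\sigma_se^{-\gamma t}$. If $T\ge3$ and $k\ge T^2$, then $((I+\frac12\Delta)^k\mathbf 1)_s\le5\sigma_s\beta^k$.
\end{lemA}

\begin{proof}
Expand $\mathbf 1$ in the vectors $\sin(\pi js/T)$, $1\le j<T$. The coefficients are at most $2$ in absolute value, and $|\sin(\pi js/T)|\le\min(j,T-j)\sigma_s$. The $j$th eigenvalue of $-\Delta$ exceeds $\gamma$ by
\[
4\sin\frac{\pi(j+1)}{2T}\sin\frac{\pi(j-1)}{2T}\ge\frac{4(j^2-1)}{T^2}.
\]
The first bound follows, since $2\sum_{j\ge1}je^{-4(j^2-1)}\le3$.

The eigenvalues of $I+\frac12\Delta$ are $\cos(\pi j/T)$, and their absolute values are symmetric under $j\mapsto T-j$. The function $e^{\theta^2/2}\cos\theta$ decreases on $[0,\pi/2]$. So for $j\le T/2$ we have $\cos(\pi j/T)\le\beta e^{-(j^2-1)\pi^2/(2T^2)}$. The second bound follows, since $4\sum_{j\ge1}je^{-(j^2-1)\pi^2/2}\le5$.
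\end{proof}

\end{document}
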